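# Homological mirror symmetry for abelian varieties over ℂ, and coisotropic branes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fukaya category of affine Lagrangians in a symplectic torus, defined by counting perturbed holomorphic polygons, converges over ℂ for every constant symplectic form and B-field. We identify it with an explicit dg category. We deduce homological mirror symmetry over ℂ for every abelian variety. On the mirror tori, the point-like objects of the split closure correspond exactly to the linear coisotropic branes of Kapustin and Orlov, and we compute the morphisms between them.

## 1. Introduction

Let $T=V/\Lambda$ be a torus of dimension $2n$ with a constant form $\Omega=B+i\omega$, where $\omega$ is symplectic. Kapustin and Orlov [KO1] observed that, for special $\Omega$, the mirror has sheaves that Lagrangians do not account for. They proposed coisotropic branes as the missing objects. Two questions have remained: what are the morphisms between these branes, and are the branes summands of complexes of Lagrangians?

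Both questions concern a fixed value of $\Omega$, so they need a Fukaya category over ℂ. For example, over the Novikov field the mirror of the standard $T^4$ is the square of the Tate curve. That curve has no complex multiplication, so the extra class found in [KO1] does not exist there.

### Previous results

* For $n=1$, mirror symmetry over ℂ is due to Polishchuk–Zaslow and Polishchuk [PZ, P2].
* In higher dimension, Fukaya [F2] built convergent multi-theta series from axiomatically specified polygon counts and proved part of the conjecture. A cohomology-level theorem for principally polarized abelian varieties is in [ACLL].
* Over non-archimedean fields there are the embeddings of Kontsevich–Soibelman [KS] and Abouzaid [Ab], and the equivalence of Abouzaid–Smith [AS] for standard tori. Convergence over ℂ is left open in [KS, §9].
* Coisotropic branes on tori are studied in [AZ, CLZ]. Qin [Q] lifts them to Lagrangians in $T\times T^\vee$ and compares Floer products for ample pairs of Lagrangians. He conjectures that dual tori have equivalent Fukaya categories.
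* Antweiler, Cortés, Holstein, Röser and Witte [ACHRW] recently attached a T-duality invariant category to every generalized complex torus, using noncommutative tori. They match morphism groups with Floer groups of affine Lagrangians. Mirror symmetry for the convergent Fukaya category is stated there as a conjecture.

### New results

A *Lagrangian brane* will be a graded affine Lagrangian subtorus $L$ with a unitary bundle $E$ of curvature $2\pi iB|_L\cdot\mathrm{Id}$.

**Theorem A.** For every $(T,\Omega)$, with the perturbations of §2, the polygon series defining all $A_\infty$ operations on Lagrangian branes converge absolutely. The branes need not be transverse and the volume need not be large. The resulting ℂ-linear category $\mathrm{Fuk}(T)$ is independent of the auxiliary choices up to quasi-isomorphism.

**Theorem B.** For every $(T,\Omega)$, $\mathrm{Fuk}(T)$ is quasi-isomorphic to the explicit dg category $\mathcal D_F$ of §4, for generic $F$. If it is nonempty, it embeds fully faithfully in the dg category of (shifts of) holomorphic vector bundles on a noncommutative complex torus.

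For a complex $n\times n$ matrix $\tau$ with $\operatorname{Im}\tau$ invertible, put
$$T_\tau=\Big((\mathbb R/\mathbb Z)^{2n},\ \sum\tau_{jk}\,dr_j\wedge d\theta_k\Big),\qquad X_\tau=\mathbb C^n/(\mathbb Z^n+\tau^t\mathbb Z^n).$$
Call $\tau$ *polarized* if there is an integer matrix $D$ such that $\tau D-(\tau D)^t$ is integral and $\operatorname{Im}\tau D>0$. This is the condition of [Q, §4.2].

Every complex abelian variety is $X_\tau$ for a polarized $\tau$: given a period matrix $(Z,\Delta)$, take $\tau=Z\Delta^{-1}$ and $D=\Delta$. Every torus with $B=0$ and $\omega$ proportional to a rational form is such a $T_\tau$.

**Theorem C.** If $\tau$ is polarized, there is a ℂ-linear equivalence, induced by $A_\infty$ functors,
$$D^\pi\mathrm{Fuk}(T_\tau)\simeq D^b\mathrm{Coh}(X_\tau).$$

A *linear coisotropic brane* is an affine coisotropic subtorus $C$ with an irreducible unitary bundle of constant curvature $-2\pi if\cdot\mathrm{Id}$, satisfying the conditions of [KO1]. These say that $f+B$ descends to $TC/\ker(\omega|_C)$ and that $\omega^{-1}(f+B)$ is a complex structure there.

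The group $G=T\times T^\vee$ acts on branes by translation and by tensoring with flat line bundles. The stabilizer $S_C$ of $C$ is the subtorus parallel to Qin's lift. Call an object $P$ *point-like* if $\mathrm{Hom}^{<0}(P,P)=0$, $\mathrm{Hom}^0(P,P)=\mathbb C$ and $\dim\mathrm{Hom}^1(P,P)\le n$.

**Theorem D.** Let $\tau$ be polarized.

1. There is a $G$-equivariant bijection $C\mapsto P_C$ from linear coisotropic branes to point-like objects of $D^\pi\mathrm{Fuk}(T_\tau)$ up to shift. It is the identity on Lagrangian branes, and is unique up to one translation on each other $G$-orbit. In particular each $P_C$ is a summand of a twisted complex of Lagrangians.
2. $\mathrm{Hom}^*(P_C,P_C)\cong\bigwedge^*\mathbb C^n$ as an algebra.
3. The set of $g$ with $\mathrm{Hom}^*(P_C,P_{gC'})\ne0$ is a coset of $S_C+S_{C'}$. For such $g$ this space is a shift of $\bigwedge^*\mathbb C^k\otimes\mathbb C^m$, where
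$$2k=\dim_{\mathbb R}(S_C\cap S_{C'}),\qquad m^2=|\pi_0(S_C\cap S_{C'})|.$$

In §7 we classify polarized tori up to derived equivalence and prove Qin's duality conjecture, after split closure, for polarized tori with $B=0$. We also show that Theorem C fails if one assumes only that $X_\tau$ is projective.

**Scope.** All Lagrangians here are affine, and we make no convergence claim for others. By Lemma 6, in the polarized case any proper Calabi–Yau enlargement of $\mathrm{Fuk}(T)$ adds only an orthogonal factor to the split closure.

**Method.** The de Rham model with continuous families of perturbations is due to Fukaya and Fukaya–Oh–Ohta–Ono [F3]. Family Floer functors and the use of irrational foliations come from [F1, F2, Ab], the Witten complex from [KS], and automatic generation from [Ga]. The new ingredient is an explicit perturbation that turns every moduli space into an affine bundle over the moduli space of discs, with polynomial bounds in the area.

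## 2. Polygons

Fix a linear complex structure on $V$ compatible with $\omega$.

### 2.1. A universal perturbation

For $d\ge2$, let $\mathcal R_d$ be the compact moduli space of stable discs $\Sigma$ with boundary points $z_0,\dots,z_d$ in counterclockwise order. *Arc $i$* runs from $z_i$ to $z_{i+1}$, with indices mod $d+1$.

For $I=\{i<j<k\}$, forgetting the other points gives a map $\varphi_I$ from $\Sigma$ to the unit disc that sends $z_i,z_j,z_k$ to $1,e^{2\pi i/3},e^{4\pi i/3}$. It is an isomorphism on one component and constant on the others. Let $c_I(\Sigma)$ be the product of the lengths of the images of arcs $i,j,k$.

Fix a nonzero radial bump function $b\ge0$ supported in the open unit disc. Let $V_d$ be the sum of one copy of $V$ for each $I$. For $w\in V_d$ define a $V$-valued $(0,1)$-form on $\Sigma$:
$$\nu(w)=\sum_I c_I(\Sigma)\,\varphi_I^*(b\,d\bar z)\otimes w_I .\tag{1}$$
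Fix a compactly supported top form of integral one on $V$, and let $\sigma$ be the product form on $V_d$.

These choices are *coherent* in the following sense. The factor $c_I$ vanishes unless all three arcs border the component on which $\varphi_I$ is nonconstant. So the restriction of $\nu$ to a component is the form (1) of that component, built from the triples of arcs bordering it. Two components share at most two arcs, so they use disjoint sets of variables $w_I$.

**Lemma 1.** Let $\Sigma$ be smooth and let $K_0,\dots,K_d\subset V$ be any Lagrangian subspaces. Consider maps $\xi:\Sigma\to V$ that send arc $i$ to $K_i$ and decay to zero at every marked point. On Sobolev spaces with a small exponential weight, $(\xi,w)\mapsto\bar\partial\xi-\nu(w)$ is surjective.

*Proof.* The operator is Fredholm. An element of its cokernel is a holomorphic $V^*$-valued one-form $\eta$ with Lagrangian boundary conditions. Since the weight is small, $\eta$ is bounded on the strip-like ends.

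The form $\eta$ annihilates every $\nu(w)$. By the mean value property it vanishes at each point $\varphi_I^{-1}(0)$. In particular it vanishes at the centres $p_1,\dots,p_{d-1}$ of the ideal triangles $(z_0,z_j,z_{j+1})$. These are distinct points.

Identify $\Sigma$ with the upper half-plane, with all $z_i$ finite, and write $\eta=h\,dz$. Extend $|h|$ to the lower half-plane by symmetry. By Schwarz reflection,
$$g(z)=|h(z)|\,\frac{\prod_{i=0}^d|z-z_i|}{\prod_{j=1}^{d-1}|z-p_j|\,|z-\bar p_j|}$$
is locally the norm of a holomorphic function on $\mathbb C\setminus\{z_i\}$, so it is subharmonic. It is bounded near each $z_i$. At infinity $h=O(|z|^{-2})$, so $g=O(|z|^{1-d})\to0$. The maximum principle gives $g=0$. ∎

Consequently the equation $\bar\partial u=\nu(w)$ can be solved for $(u,w)$ with any prescribed admissible values at the marked points. By coherence the same holds on nodal discs, with prescribed values at the nodes as well.

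### 2.2. Moduli spaces

Let $\boldsymbol\ell=(\ell_0,\dots,\ell_d)$ be affine Lagrangians in $V$ with $\ell_{i-1}\cap\ell_i\neq\emptyset$ for all $i$. Write $\ell_i=K_i+v_i$ with $v_i\perp K_i$.

Let $M(\boldsymbol\ell)$ be the set of $(\Sigma,w,u)$, where $u:\Sigma\to V$ is continuous, has finite energy, sends arc $i$ to $\ell_i$, and satisfies $\bar\partial u=\nu(w)$. Put $\mathrm{ev}_i=u(z_i)$. By Stokes' theorem, $A=\int u^*\omega$ depends only on $\boldsymbol\ell$. We have
$$\tfrac12\|du\|^2=A+\|\nu(w)\|^2.\tag{2}$$
Applying (2) to the difference of two solutions shows that $u$ is determined by $(\Sigma,w,\mathrm{ev}_0)$.

For affine Lagrangians $\ell,\ell'$ with directions $K,K'$, we have $(K+K')^\perp=i(K\cap K')$. So there is a unique $\delta\in K\cap K'$ such that $\ell+i\delta$ meets $\ell'$, and $|\delta|=\operatorname{dist}(\ell,\ell')$. A holomorphic map of a strip with boundary on $\ell,\ell'$ has an expansion
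$$u(s+it)=p+\delta\,(s+it)+\sum_{\kappa\ne0}a_\kappa e^{\kappa(s+it)}.\tag{3}$$
Here $\kappa$ runs over a discrete subset of ℝ determined by $K,K'$. The terms of $\partial_su$ are orthogonal on each segment $\{s\}\times[0,1]$.

Near a given stable disc we use the usual gluing charts. The parameter $r$ varies the complex structure away from the special points, and each node $e$ is replaced by a neck $[0,R_e]\times[0,1]$. We take $(r,\rho)$, with $\rho_e=1/R_e$, as coordinates. A change of chart multiplies $e^{-\pi R_e}$ by a positive smooth function, so these coordinates make $\mathcal R_d$ a manifold with corners.

Each neck has a vector $\delta_e$ as above, which depends linearly on $v=(v_i)$. Let $\mathcal R(\boldsymbol\ell)\subset\mathcal R_d$ be the open set where $\rho_e>0$ whenever $\delta_e\neq0$. If $\delta_e=0$ we set $R_e\delta_e=0$.

**Lemma 2.** The map $(\Sigma,w,\mathrm{ev}_0)$ embeds $M(\boldsymbol\ell)$ as a smooth affine subbundle of $\mathcal R(\boldsymbol\ell)\times V_d\times V$. Moreover, $\mathcal R_d$ is covered by finitely many charts in which the fibre is parametrized by a vector $y$ and
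$$(w,\mathrm{ev}_0,\dots,\mathrm{ev}_d)=\mathsf A(r,\rho)\big(y,\ v,\ (R_e\delta_e)_e\big).\tag{4}$$
The charts and the smooth family of linear maps $\mathsf A$ depend only on the $K_i$. As functions of $y$, the pair $(w,\mathrm{ev}_0)$ is injective and $\mathrm{ev}_0$ is onto $\ell_0\cap\ell_d$.

*Proof.* Fix a stable disc $\Sigma_0$. Choose its strip-like ends disjoint from the supports of $\nu$ and of the variation $r$, throughout a small chart. Let $Z$ be the compact part of $\Sigma_0$ together with the segment $[0,2]\times[0,1]$ of each end. Let $H$ be the space of $L^2$ forms of type $(0,1)$ supported in $Z$.

First choose a map $u^0$ with the required boundary values. Take it constant on the ends and of the form $p_e+\delta_e(s+it)$ on each neck, and patch with a fixed partition of unity on $Z$. We can arrange that $u^0|_Z$, and hence $\bar\partial u^0\in H$, is linear in $(v,(R_e\delta_e))$.

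Next consider pairs $(\xi,w)$ on $\Sigma_0$, where $\xi$ has boundary in the $K_i$, is continuous at the special points, and satisfies $f:=\bar\partial\xi-\nu(w)\in H$. By Lemma 1 these pairs are parametrized by $(y,f)\in N\oplus H$, where $N$ is the finite-dimensional kernel.

At a node, let $\xi',\xi''$ be the two branches and $m$ their common value. Let $\chi$ be a cutoff function with $\chi=0$ on $s\le1$ and $\chi=1$ on $s\ge2$. On the neck define
$$\xi_\rho=m+\chi(R-s)\,(\xi'-m)(s,t)+\chi(s)\,(\xi''-m)(R-s,1-t).$$
The error caused by the cutoffs is supported in $Z$ and involves only the tails of the branches at distance at least $R-2$. By (3), as an operator $N\oplus H\to H$ it is $O(e^{-cR})$ together with all its $R$-derivatives. So it is smooth in $\rho$ and vanishes at $\rho=0$. The form $\nu$ is smooth in $(r,e^{-\pi R_e})$, hence in $(r,\rho)$.

The equation for $u=u^0+\xi_\rho$ therefore reads
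$$f+\mathsf K(r,\rho)(y,f)+\bar\partial u^0=0,$$
where $\mathsf K$ is a smooth family of bounded operators vanishing at the centre of the chart. Solving for $f$ by a Neumann series gives (4).

At the centre, $y\mapsto(w,\mathrm{ev}_0)$ is injective by (2), and $y\mapsto\mathrm{ev}_0$ is onto by Lemma 1. Both properties persist nearby. By Lemma 1 and additivity of the index, the solution space over each disc of $\mathcal R(\boldsymbol\ell)$ in the chart has dimension $\dim N$. So we have found all solutions. ∎

**Lemma 3.** Fix the $K_i$ and $\delta_0>0$. Suppose that any two of the $\ell_i$ either meet or are at distance at least $\delta_0$. There is a constant $C$, independent of $v$, such that every solution with $w\in\operatorname{supp}\sigma$ satisfies
$$A\ge-C,\qquad|\mathrm{ev}_i-\mathrm{ev}_0|\le C(1+|A|),\qquad R_e\le C(1+|A|)\ \text{ if }\delta_e\neq0 .$$

*Proof.* By (2), $\|du\|^2\le2A+C$, which gives the first bound. By (3), $|\delta_e|^2R_e\le\|du\|^2$. This gives the third bound, and also $|\delta_e|R_e\le\|du\|^2/\delta_0$.

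On any unit square in a neck or an end, the mean of the last sum in (3) is at most $C\|du\|$. So the means of $u$ over the first and last squares of a neck differ by at most $|\delta_e|R_e+C\|du\|$. Likewise, the value at a special point is within $C\|du\|$ of the mean over the first square of its end. By the Poincaré inequality, the means over any two such squares in one component of $Z$ differ by at most $C\|du\|$. Adding these estimates along the tree of components gives the second bound. ∎

## 3. The convergent Fukaya category

A *lift* of $L$ is a component $\ell$ of its preimage in $V$. Choose a primitive $\beta$ of $B$ on $V$. On each lift, $\nabla-2\pi i\beta$ is flat. Let $E_\ell$ be its Hermitian space of flat sections.

Translation by $\lambda\in\Lambda$ changes $\beta$ by an exact form. It therefore gives unitary maps $E_\ell\to E_{\ell+\lambda}$, defined up to one phase common to all branes and all lifts. So $\Lambda$ acts on the spaces $\mathrm{Hom}(E_\ell,E_{\ell'})$ compatibly with composition. Composing in these spaces is the same as inserting the usual factor $e^{2\pi i\int u^*B}\,\mathrm{Hol}(\partial u)$.

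Define
$$\hom(L,L')=\Omega^*\big(L\cap L';\mathrm{Hom}(E,E')\big),\qquad\mu_1=\pm d .$$
An element is a $\Lambda$-invariant family of forms on the sets $\ell\cap\ell'$, with values in $\mathrm{Hom}(E_\ell,E_{\ell'})$.

Each brane carries its translation-invariant spin structure. The degree shifts, orientation lines and signs are the standard ones for clean intersections [FOOO, Ch. 8; F3, §3], and we suppress them. The factors $V_d$ are complex and do not affect them.

For $d\ge2$, the $(\ell_0,\ell_d)$ component of the product is
$$\mu_d(a_d,\dots,a_1)=\sum_{\ell_1,\dots,\ell_{d-1}}\pm\, e^{-2\pi A(\boldsymbol\ell)}\ \mathrm{ev}_{0*}\big(\mathrm{ev}_d^*a_d\wedge\dots\wedge\mathrm{ev}_1^*a_1\wedge w^*\sigma\big).\tag{5}$$
For pairwise transverse branes, the fibre integral is the signed number of perturbed holomorphic polygons, averaged over $w$.

**Convergence.** Lemma 3 applies, because sums of rational subspaces are rational. By Lemmas 2 and 3, $\mathrm{ev}_0$ is a submersion on every stratum and is proper on the support of $w^*\sigma$. So each term of (5) is a smooth form.

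By $\Lambda$-invariance it suffices to estimate it for $p=\mathrm{ev}_0$ in a fixed compact set. By Lemma 3, all lifts of a contributing tuple pass within $C(1+|A|)$ of $p$. Hence the number of contributing tuples with $|A|\le t$ grows at most polynomially in $t$.

In a chart of Lemma 2, split $y=(y',y'')$ so that $(r,\rho,y',p)$ are coordinates. On the support of the integrand, $v$ is bounded by a polynomial in $|A|$. So are $R_e$ and $\partial R_e/\partial\rho_e=-R_e^2$ whenever $\delta_e\neq0$. By injectivity in (4), so is $y$. Thus the domain of integration, the integrand and its $p$-derivatives are all polynomially bounded.

It follows that each term of (5) has $C^k$ norm at most
$$C_k\,(1+|A|)^{N_k}\,e^{-2\pi A}\prod_i\|a_i\|_{C^k}.\tag{6}$$
Since $A\ge-C$, the series converges absolutely in every $C^k$.

**The $A_\infty$ relations.** The codimension-one faces of $M(\boldsymbol\ell)$ lie over discs with one node. By coherence, each face is a fibre product of two smaller moduli spaces, times the unused variables $w_I$. Those variables integrate to one, and the areas add. Stokes' theorem gives the $A_\infty$ relation for each tuple $\boldsymbol\ell$, and (6) allows us to sum over tuples.

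This proves Theorem A, except for independence of choices. That, and the existence of cohomological units, follow from Proposition 4.

## 4. A dg model

Let $F\subset V$ be any Lagrangian subspace, not necessarily rational. Put $Q=V/F$ and let $F_x$ be the leaf over $x\in Q$.

If $L$ is transverse to $F$, each lift $\ell$ meets $F_x$ in one point $\ell(x)$. For fixed $x$ these points form a translate of a lattice in $F$. For two lifts, define a closed one-form on $Q$ by
$$\alpha_{\ell\ell'}=\omega(\ell'(x)-\ell(x),\,\cdot\,).$$

The objects of $\mathcal D_F$ are the branes transverse to $F$. A morphism is a $\Lambda$-invariant matrix
$$\phi_{\ell\ell'}\in\Omega^*(Q)\otimes\mathrm{Hom}(E_\ell,E_{\ell'})$$
that, with all its derivatives, decays faster than any power of $|\ell'(x)-\ell(x)|$. Composition is matrix multiplication with the wedge product. The differential is $d+2\pi\alpha_{\ell\ell'}\wedge$. Each object is shifted by its Maslov index relative to $F$.

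Let $\mathrm{Fuk}_F\subset\mathrm{Fuk}(T)$ be the full subcategory on the same objects. There are only countably many rational subspaces, so $\mathrm{Fuk}_F=\mathrm{Fuk}(T)$ for generic $F$.

**Proposition 4.** There is an $A_\infty$ quasi-isomorphism $\Phi:\mathrm{Fuk}_F\to\mathcal D_F$.

*Proof.* **Construction.** For $d\ge1$, take the union over $x$ of the spaces $M(F_x,\ell_0,\dots,\ell_d)$. The leaf $F_x$ meets every lift, so no $\delta_e$ depends on $x$. By Lemma 2 the union is smooth and submerses onto $Q$. Define
$$\Phi_d(a_d,\dots,a_1)_{\ell_0\ell_d}=\sum_{\ell_1,\dots,\ell_{d-1}}\pm\,e^{-2\pi A(x)}\ x_*\big(\mathrm{ev}^*a_d\wedge\dots\wedge\mathrm{ev}^*a_1\wedge w^*\sigma\big),$$
where $a_j$ is evaluated at the corner on $\ell_{j-1}\cap\ell_j$.

Computing the area with a primitive of $\omega$ that vanishes on the leaves gives $dA=\alpha_{\ell_0\ell_d}$. Lemma 3 gives $|\ell_d(x)-\ell_0(x)|\le C(1+|A|)$. So the proof of (6) applies, with $x$ in place of $p$. It gives both convergence and rapid decay.

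For any form $\psi$ we have $(d+2\pi\alpha)(e^{-2\pi A}\psi)=e^{-2\pi A}d\psi$. Now apply Stokes' theorem along the fibres over $Q$. A node between $\ell_i$ and $\ell_j$ contributes $\Phi(\dots,\mu(\dots),\dots)$. A node between $F_x$ and $\ell_j$ gives a fibre product over $Q$. After summing over $\ell_j$, it contributes the matrix product $\Phi_{d-j}\Phi_j$. These are the $A_\infty$ functor equations, with the signs of the Yoneda module of $F_x$.

**Cohomology of $\mathcal D_F(L,L')$.** Let $K_0=K\cap K'$ and $\Lambda_0=\Lambda\cap K_0$, and split $Q=K_0\oplus Q_1$. The complex decomposes over the $\Lambda$-orbits of pairs $(\ell,\ell')$. Each pair has stabilizer $\Lambda_0$.

After a choice of origin, $\alpha_{\ell\ell'}=dq+\gamma$. Here $q$ is a fixed nondegenerate quadratic form on $Q_1$, and $\gamma\in K_0^*$ vanishes exactly when $\ell$ meets $\ell'$.

Diagonalize the unitary action of $\Lambda_0$ on $\mathrm{Hom}(E_\ell,E_{\ell'})$ and expand in Fourier modes $e^{2\pi im\cdot x}$ along $K_0$. On each mode the differential is
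$$2\pi\zeta\wedge{}+(d_{Q_1}+2\pi\,dq\wedge),\qquad\zeta=\gamma+im .$$
If $\zeta\ne0$, contraction with $\bar\zeta/(2\pi|\zeta|^2)$ is a contracting homotopy. The nonzero $\gamma$ are bounded away from zero, and only finitely many orbits have $\gamma=0$. So these homotopies are uniformly bounded and preserve rapid decay.

It remains to treat the modes with $\zeta=0$. Write $q=|x_+|^2-|x_-|^2$, and let $Q_-\subset Q_1$ be the negative coordinate subspace, of dimension $n_-$. By the Hermite expansion, the Schwartz complex of $d+2\pi\,dq$ has one-dimensional cohomology, spanned by
$$e^{-2\pi(|x_+|^2+|x_-|^2)}\,dx_- .\tag{7}$$
So each orbit of intersecting pairs contributes $\bigwedge^*K_0^*\otimes\mathrm{Hom}(E_\ell,E_{\ell'})^{\Lambda_0}$. This is also its contribution to $H^*\hom(L,L')$. It therefore suffices to show that $\Phi_1$ is injective on cohomology, one orbit at a time.

**Injectivity.** Put the origin in $\ell\cap\ell'$. The triangles $(x,w,u)$ then form a vector space $M$, and $A(x)=q(x)$.

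For fixed $x$ the index of $\bar\partial$ is $-n_-$. To see this, deform the complex structure so that the problem splits into lines. A line contributes $0$, $0$ or $-1$ according as $q$ is positive, zero or negative on it. Hence $\dim M=3n-n_-$.

By (2), the kernel of $w:M\to V$ injects into $Q$ as a subspace $Q_+$ on which $q\ge0$. Its dimension is at least $n-n_-$, so $Q=Q_+\oplus Q_-$. The constant maps show that $K_0\subset Q_+$.

Let $M'=x^{-1}(K_0\oplus Q_-)$, which has dimension $2n+\dim K_0$. Let $x_0$ denote the $K_0$-component of $x$. The map $(x_0,w):M'\to K_0\times V$ is injective, hence an isomorphism. On $M'$, evaluation at the corner in $\ell\cap\ell'$ equals $x_0$ plus a linear function of $w$.

Now consider the chain map to forms on $K_0$ given by
$$\phi\mapsto\int_{Q_-}e^{2\pi q}\,\phi|_{K_0\oplus Q_-}.$$
For a constant form $a$, it sends $\Phi_1(a)$ to $\pm\int_V\mathrm{ev}^*a\wedge\sigma=\pm a$. Constant forms represent all cohomology classes of the source, so $\Phi_1$ is injective on cohomology. ∎

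The category $\mathcal D_F$ does not involve the complex structure, $b$ or $\sigma$. This completes the proof of Theorem A.

**Duality.** The functional $\phi\mapsto\int_L\operatorname{tr}\phi_{\ell\ell}$ is a closed graded trace on $\mathcal D_F$. The pairing it defines is perfect on cohomology. This follows from (7) and Poincaré duality on $K_0/\Lambda_0$, since reversing a pair replaces $q$ by $-q$. The trace extends to twisted complexes and their summands. Hence $D^\pi\mathrm{Fuk}(T)$ has finite-dimensional total Hom spaces and
$$\mathrm{Hom}(P,P')\cong\mathrm{Hom}(P',P[n])^*.\tag{8}$$

**Proof of Theorem B.** Take $F$ generic and fix an irreducible brane $L_0$. Apply the Fourier decomposition above to $\mathcal A=\mathcal D_F(L_0,L_0)$, where $K_0=Q$.

By Schur's lemma, each mode $\zeta$ that occurs is spanned, in degree zero, by a single unitary element $U_\zeta$. So these modes form a group, which is a lattice of rank $2n$ in $Q^*\otimes\mathbb C$. They satisfy
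$$U_\zeta U_{\zeta'}\in U(1)\cdot U_{\zeta+\zeta'},\qquad dU_\zeta=2\pi\zeta\,U_\zeta .$$
Thus $\mathcal A$ is the Dolbeault algebra of a noncommutative complex torus.

For any $L$, choose a partition of unity $\sum\chi_j^2=1$ on $L$ with small supports. Lift each support to some $\ell_j$, and fix a lift $\ell_0$ of $L_0$. If the supports are small enough, their images in $Q$ are disjoint from their nontrivial translates under the stabilizer of $\ell_0$.

Place $\chi_j$ times matrix units in the entries $(\ell_j,\ell_0)$ and $(\ell_0,\ell_j)$, and sum over $\Lambda$. This writes $1_L$ as a finite sum of products through $L_0$. So, ignoring differentials and shifts, $L$ is a summand of $L_0^{\oplus N}$.

It follows that $\mathcal D_F(L_0,L)$ is the Dolbeault complex of a finitely generated projective module with a flat $\bar\partial$-connection. It also follows that $\mathcal D_F(L_0,-)$ is an isomorphism on morphism complexes. ∎

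## 5. Mirror symmetry

Let $T=T_\tau$, $X=X_\tau$ and $F=\{r=0\}$. Write points of $X$ as $z=y+\tau^tr$, with $r,y\in(\mathbb R/\mathbb Z)^n$. The $(0,1)$-parts of the $dr_j$ form a basis of the constant $(0,1)$-forms, and we denote them again by $dr_j$. The $(0,1)$-part of $dy$ is then $-\tau^tdr$.

**Lemma 5.** For every $\tau$, there are holomorphic bundles $\mathcal E_L$ on $X$ such that, up to the shifts of objects,
$$\mathcal D_F(L,L')=\Omega^{0,*}\big(X;\mathrm{Hom}(\mathcal E_L,\mathcal E_{L'})\big),$$
compatibly with differentials and composition.

*Proof.* Let $\mathcal S(L)$ be the space of Schwartz sections of $E$ on the preimage of $L$ in $(\mathbb R/\mathbb Z)^n_r\times\mathbb R^n_\theta$. Let functions of $r$ act by multiplication. Let $e^{-2\pi im\cdot y}$ act by pushforward $t_m$ along $\theta\mapsto\theta+m$.

Locally in $r$, the group $\mathbb Z^n$ permutes the sheets freely with finitely many orbits. By Fourier series, $\mathcal S(L)$ is therefore the module of smooth sections of a bundle $\mathcal E_L$ on $X$. Put
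$$\bar\partial=\nabla+2\pi i\,\theta\cdot\tau^tdr.\tag{9}$$
Then $[\bar\partial,t_m]=2\pi i\,(m\cdot\tau^tdr)\,t_m$, which is the Leibniz rule.

Take $\beta=-\theta\cdot\operatorname{Re}\tau^tdr$. In the frames $E_\ell$, the operator (9) becomes $d-2\pi\,\theta\cdot\operatorname{Im}\tau^tdr$. It has square zero because $\ell$ is Lagrangian.

In these frames a smooth bundle map is exactly a $\Lambda$-invariant rapidly decaying matrix. Its commutator with $\bar\partial$ is given by $d+2\pi\alpha_{\ell\ell'}$. ∎

**Lemma 6.** Let $X$ be smooth and projective. Let $\mathcal C$ be a triangulated category with finite-dimensional total Hom spaces that satisfies (8). If $\mathcal B\simeq D^b(X)$ is a full triangulated subcategory, then $\mathcal C=\mathcal B\oplus\mathcal B^\perp$.

*Proof.* The category $D^b(X)$ is saturated, so $\mathcal B$ is admissible [BK, BV]. By (8), its left and right orthogonals agree. ∎

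**Proof of Theorem C.** For $k\ge0$ let $L_k=\{\theta=-kDr\}$. The hypothesis says that $\Omega|_{L_1}$ is real and integral. So $L_1$ carries a rank one brane $E$. Give $L_k$ the bundle $E^{\otimes k}$.

We have $\mathcal E_{L_0}=\mathcal O_X$. The term added to $\nabla$ in (9) is linear in $\theta$, so convolution in $\theta$ identifies $\mathcal E_{L_k}$ with $\mathcal E_{L_1}^{\otimes k}$.

For the pair $(L_0,L_1)$ we have $q(r)=\frac12\,r\cdot(\operatorname{Im}\tau D)r>0$. By §4, the cohomology of $\mathcal E_{L_1}$ is nonzero and concentrated in degree zero. A line bundle on a complex torus with this property is ample. The positive powers of an ample line bundle split-generate $D^b(X)$ [O2]. Proposition 4 and Lemma 5 now give
$$\mathcal B:=D^\pi\mathrm{Fuk}_F\simeq D^b(X).$$

It remains to show that every brane $L$ lies in $\mathcal B$. We may assume that $L$ is irreducible, so that $\mathrm{Hom}^0(L,L)=\mathbb C$. By Lemma 6, $L$ lies in $\mathcal B$ or in $\mathcal B^\perp$. Transverse Lagrangian tori intersect and have nonzero Floer cohomology, so it suffices to find $k$ with $L_k$ transverse to $L$.

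Suppose there is none. Then the complexified direction $K_{\mathbb C}$ of $L$ meets $\{\theta=-tDr\}$ nontrivially for every $t\in\mathbb C$, since this condition is polynomial in $t$. At $t=i$ we obtain a nonzero $v=(r,-iDr)\in K_{\mathbb C}$ with
$$\omega(v,\bar v)=2i\,r\cdot(\operatorname{Im}\tau D)\bar r\neq0.$$
This is impossible, because $K$ is a real Lagrangian subspace. ∎

## 6. Coisotropic branes

### 6.1. Linear branes

For any real torus $V/\Lambda$, let $\Gamma=\Lambda\oplus\Lambda^*$, with the quadratic form $(x,\xi)\mapsto\xi(x)$. Put $G=\Gamma_{\mathbb R}/\Gamma$.

A *linear brane* is an affine subtorus $C$ with an irreducible unitary bundle $E$ of constant curvature $-2\pi if\cdot\mathrm{Id}$. The element $(x,\xi)\in G$ translates it by $x$ and tensors it with the flat connection $d-2\pi i\xi$. To the brane we attach the rational maximal isotropic subspace
$$W_C=\{(x,\xi):x\in TC,\ \xi|_{TC}=\iota_xf\}\subset\Gamma_{\mathbb R}.$$

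**Lemma 7.** The map $C\mapsto W_C$ is a bijection from $G$-orbits of linear branes to rational maximal isotropic subspaces. The stabilizer of $C$ is the subtorus $S_C=W_C/(W_C\cap\Gamma)$. The kernel of $S_C\to V/\Lambda$ has $(\operatorname{rk}E)^2$ components.

*Proof.* A rational maximal isotropic subspace is the same as a rational pair $(TC,f)$. Given $C$ and $f$, the bundles $E$ correspond to irreducible projective unitary representations of $\Lambda_C=\pi_1C$ with commutator determined by $f$.

Let $\Lambda_f=\{\lambda\in\Lambda_C:\iota_\lambda f\text{ is integral}\}$. By the Stone–von Neumann theorem, these representations exist, have dimension $[\Lambda_C:\Lambda_f]^{1/2}$, and are classified by the scalars through which $\Lambda_f$ acts.

So flat line bundles act transitively on them. The form $\xi$ acts trivially exactly when $\xi|_{TC}$ lies in $\Lambda_f^*=\Lambda_C^*+\iota_{\Lambda_C}f$. Translation by $x\in TC$ has the same effect as $\xi=-\iota_xf$. Hence the stabilizer in $\Gamma_{\mathbb R}$ is $W_C+\Gamma$, and the kernel in question has component group $\Lambda_f^*/\Lambda_C^*$. ∎

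For $(T,\Omega)$, the isomorphism
$$\Gamma_{\mathbb R}\to V^*\otimes\mathbb C,\qquad(x,\xi)\mapsto\xi+\iota_x\Omega,$$
defines a complex structure $J$ on $\Gamma_{\mathbb R}$, the one used in [Q].

The subspace $W_C$ is $J$-invariant exactly when $C$ is a coisotropic brane [Gu]. Indeed, invariance on the vectors with $x=0$ says that $C$ is coisotropic and that $f+B$ kills its null directions. Invariance on the remaining vectors says that $(\omega^{-1}(f+B))^2=-1$ on the quotient.

For an abelian variety $X$, we have $G=X\times\widehat X$. Here $W_C$ is a complex subspace exactly when $C$ is complex and $f$ has type $(1,1)$. The resulting holomorphic bundles are precisely the simple semi-homogeneous bundles on $C$. In one direction, holomorphic maps between bundles with the same $f$ are parallel, so our bundles are simple and pairwise non-isomorphic. In the other, every simple semi-homogeneous bundle is the pushforward of a line bundle under an isogeny [M1, Thm 5.8].

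We use the following theorem of de Jong and Olsson [dJO]: *the point-like objects of $D^b(X)$, with $n=\dim X$, are exactly the shifts of simple semi-homogeneous bundles on translates of abelian subvarieties.*

So Lemma 7 classifies point-like objects on $X$. Up to shift and the action of $G$, they correspond to the rational maximal isotropic complex subspaces of $\Gamma_{\mathbb R}$.

### 6.2. Proof of Theorem D

**Equivariance.** Each $g\in G$ acts on $\mathrm{Fuk}(T)$ and on $\mathcal D_F$, and commutes with $\Phi$, because the perturbation (1) is translation invariant.

Write $g=(x,\xi)$ with $x=(a,c)$ and $\xi=\hat a\cdot dr+\hat c\cdot d\theta$. The construction in Lemma 5 shows that the four components act as follows, naturally in morphisms.

* $a$ translates the coordinate $r$ of $X$.
* $\hat c$ translates the coordinate $y$. The identification is multiplication by $e^{2\pi i\hat c\cdot\theta}$.
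* $\hat a$ and $c$ add $-2\pi i(\hat a-\tau c)\cdot dr$ to (9). That is, they tensor with the flat connection $d-2\pi i(\hat a\cdot dr+c\cdot dy)$.

So the equivalence of Theorem C intertwines the two group actions through the isomorphism $\Gamma_T\cong\Gamma_X$ that exchanges $c$ and $\hat c$. This isomorphism preserves the quadratic forms. It also preserves the complex structures, because
$$\xi+\iota_x\Omega=(\hat a-\tau c)\cdot dr+(\hat c+\tau^ta)\cdot d\theta,$$
and the two coefficients are holomorphic coordinates on $\widehat X$ and $X$. These statements about $\Gamma_T\cong\Gamma_X$ hold for every $\tau$.

**Part 1.** By §6.1, both sets are $G$-sets of the form $\coprod_WG/S_W$. Here $W$ runs over the rational maximal isotropic complex subspaces and $S_W=W/(W\cap\Gamma)$. This gives an equivariant bijection, unique up to a translation on each orbit.

An irreducible Lagrangian brane $L$ has endomorphisms $H^*(L)$, so it is point-like. Its stabilizer as an object contains $S_L$, and is a torus of the same dimension, so it equals $S_L$. We may therefore take $P_L=L$.

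**Part 3.** Let $P,P'$ be point-like objects on $X$ with stabilizers $S,S'$. Apply the automorphism $(p,p')\mapsto(p-p',p)$ of $X\times X$, followed by the Fourier–Mukai transform [M2] in the second variable. This is an equivalence $D^b(X\times X)\to D^b(G)$. It takes $P^\vee\boxtimes P'$ to an object $\mathcal H$ whose derived fibre at $g$ is $\mathrm{RHom}(P,gP')$.

By the Künneth formula, $\mathcal H$ is point-like on the $2n$-dimensional abelian variety $G$. The Fourier–Mukai transform exchanges translations and twists by $\mathrm{Pic}^0$. So the stabilizer of $\mathcal H$ is identified with $S\times S'$, and the translation part of $(s,s')$ is $s-s'$.

By Lemma 7, $\mathcal H$ is a shift of a bundle of rank $m$ on a coset of $S+S'$, where $m^2=|\pi_0(S\cap S')|$. This coset has complex codimension $k$. The Koszul resolution gives the stated derived fibres.

**Part 2.** Tensoring with a high power of an ample bundle and applying the Fourier–Mukai transform turns $P$ into a shifted vector bundle $\mathcal E$. The algebra map $H^*(\mathcal O)\to\mathrm{Ext}^*(\mathcal E,\mathcal E)$ is split injective by the trace. Both sides have dimension $2^n$ by Part 3. ∎

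**Comparison with the predictions.** Part 2 is the endomorphism algebra proposed in [KO1]. For transverse lifts, Part 3 says that the dimension of the morphism space is the square root of the number of intersection points of Qin's lifts.

If $C$ is space-filling and $L$ is Lagrangian, both of rank one, and $f+B$ is nondegenerate on $L$, then $m=|\int_Le^{f+B}|$. This is the dimension of the quantization of $L$, as predicted by Gukov and Witten [GW].

The objects $P_C$ are also essentially forced. Suppose another definition of coisotropic Floer theory extends $\mathrm{Fuk}(T)$ and its $G$-action, is proper, and satisfies (8). Suppose that in it $C$ is point-like and is not orthogonal to all Lagrangian branes. Then Lemma 6 and Part 1 show that $C$ is a shifted translate of $P_C$.

## 7. Duality, and the role of the polarization

**Corollary 8.** Let $\tau,\tau'$ be polarized. Then $D^\pi\mathrm{Fuk}(T_\tau)\simeq D^\pi\mathrm{Fuk}(T_{\tau'})$ if and only if there is an isometry $\Gamma\cong\Gamma'$ that commutes with $J$.

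If $\tau D$ is symmetric, in particular if $B=0$, then $T_\tau$ and its dual torus have equivalent split-closed Fukaya categories.

*Proof.* By Orlov and Polishchuk [O1, P1], abelian varieties $X,X'$ are derived equivalent exactly when there is an isomorphism $X\times\widehat X\cong X'\times\widehat X'$ preserving the quadratic forms on $H_1$. See [KO2] for this formulation. The first claim follows from Theorem C and §6.2.

The dual torus is $T_{\tau^{-1}}$ [Q, §3.2]. It is polarized by $-D^t$, because $-\tau^{-1}D^t=-D(\tau D)^{-1}D^t$ is symmetric with positive imaginary part. Multiplication by $\tau^t$ identifies $X_{\tau^{-1}}$ with $X_\tau$. ∎

**Proposition 9.** There is a four-torus $T_\tau$ such that $X_\tau$ is projective but $D^\pi\mathrm{Fuk}(T_\tau)\not\simeq D^b(X_\tau)$.

*Proof.* Let $(X,\Theta)$ be a principally polarized abelian surface of Picard rank one. Choose a basis of $H_1(X,\mathbb Z)$ with $\Theta(e_1,e_2)\ne0$. Since $X$ is simple, $e_1$ and $e_2$ are independent over ℂ. So $X=X_\tau$, with $y$ the coordinates along $e_1,e_2$.

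The rational maximal isotropic complex subspaces are the $W_t$ with $t\in\mathbb P^1(\mathbb Q)$. They correspond to bundles with $f=t\Theta$, and to points when $t=\infty$. They are pairwise transverse.

Since $\Theta$ is nondegenerate on the $y$-plane, $W_t$ projects onto $V$ for $t\neq0,\infty$. These values of $t$ therefore give space-filling branes on $T_\tau$. Hence the Lagrangian branes form just two parallel families.

Suppose there were an equivalence. Irreducible Lagrangian branes would go to point-like objects. Distinct members of one family have zero Floer cohomology, so by the computation in Part 3 their images have the same $t$. Mukai's $SL_2(\mathbb Z)$-action [M2] is transitive on $\mathbb P^1(\mathbb Q)$. We may thus assume that every irreducible Lagrangian brane goes to a shift of a point or of a semistable bundle of one fixed slope.

Modulo sheaves of finite length, the slope-semistable sheaves of that slope are closed under kernels, cokernels and extensions. Complexes with such cohomology sheaves form a proper thick subcategory of $D^b(X)$. It contains the images of all Lagrangian branes, which is a contradiction. ∎

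So on polarized tori the split closure supplies all linear coisotropic branes, as suggested in [AS]. On the torus of Proposition 9 the split closure of the affine Lagrangians is too small, and the ample line bundles of the mirror correspond to space-filling branes, as Kapustin and Orlov proposed.
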